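\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\MM}{\mathcal{M}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{ex}{Model Case}
\newtheorem{claim}{Claim}

\begin{document}

\title[Sharp mass and Aleksandrov--Fenchel inequalities]
{Sharp mass and Aleksandrov--Fenchel inequalities for conformally flat
manifolds with boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the mass of a conformally flat exterior region with non-negative
scalar curvature and minimal boundary is at least twice the normalized Euclidean
total mean curvature of the boundary. This inequality and the sharp volumetric
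Penrose inequality hold in all dimensions with no further hypothesis. We also
prove a sharp Aleksandrov--Fenchel (Minkowski) type inequality for all closed
hypersurfaces of $\R^n$, $n\ge4$. It gives the classical inequality between total
mean curvature and area for every $2$-convex domain, and for a wider class of
mean-convex domains, without star-shapedness or outer-minimization. The cases of
equality are determined.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

When an asymptotically flat metric is conformal to the exterior of a Euclidean
domain, one can try to bound its mass from below by the Euclidean geometry of the
domain.

For mean-convex domains Schwartz \cite{S} obtained a bound in terms of volume.
Jauregui \cite{J} obtained bounds in terms of total mean curvature and, for
star-shaped components, of area. These miss the Schwarzschild value by a factor
of two. Freire and Schwartz \cite{FS} reached the sharp volumetric constant, and
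proved Bray's mass-capacity inequality \cite{Bray} without the positive mass
theorem, under conditions on the boundary values of the conformal factor.
Mazurowski and Yao \cite{MY} removed these conditions, and mean-convexity, from
the volumetric inequality when the domain is a topological ball in $\R^3$.

The passage from total mean curvature to area rests on the Aleksandrov--Fenchel,
or Minkowski, inequality for $\Sigma=\partial\Omega\subset\R^n$:
\begin{equation}\label{mink}
\MM(\Sigma):=\frac1{(n-1)\omega_{n-1}}\int_\Sigma H_0\,d\sigma_0
\ \ge\ \left(\frac{|\Sigma|}{\omega_{n-1}}\right)^{\frac{n-2}{n-1}}.
\end{equation}
Here $H_0=\kappa_1+\dots+\kappa_{n-1}$ is the Euclidean mean curvature,
$|\Sigma|$ is the Euclidean area, and $\omega_{n-1}$ is the area of the unit
sphere. Whether \eqref{mink} holds whenever $H_0\ge0$ is a long-standing
question. The answer is yes if $\Omega$ is star-shaped \cite{GL} or
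outer-minimizing (Huisken; see \cite{FS,AFM}). For $n=3$ it has just been answered
affirmatively by Li and Li \cite{LL}, with independent proofs in \cite{FM,LW}. For
$n\ge4$ it appears to have been open even for \emph{$2$-convex} domains, those
whose boundary has non-negative mean and scalar curvature. In that class Chang
and Wang \cite{CW1,CW2} (see also Qiu \cite{Q}) obtained \eqref{mink} with a
non-sharp constant, and the weaker sharp inequality with volume in place of area.

\begin{defn}
A \emph{conformally flat exterior} is a connected manifold
$M=\R^n\setminus\Omega$, $n\ge3$, where $\Omega$ is a non-empty smooth bounded open
set, with a metric $g=u^{\frac4{n-2}}\delta$, $u>0$ smooth, such that:
\begin{itemize}
\item $g$ is asymptotically flat, $u\to1$ at infinity, and $R_g\ge0$;
\item $\Sigma=\partial\Omega$ is minimal for $g$.
\end{itemize}
\end{defn}

The CF-manifolds of \cite{FS} are the conformally flat exteriors with $H_0>0$.
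Our results are as follows; the capacities $C_0$ and $C_g$ are defined in
Section~2.

\begin{thm}\label{mass}
Let $(M,g)$ be a conformally flat exterior of ADM mass $m$.
\begin{itemize}
\item[(a)] Mass and total mean curvature: $m\ge2\MM(\Sigma)$.
\item[(b)] Mass and capacity: $m\ge 2C_0(\Sigma)$ and $m\ge C_g(\Sigma)$.
\item[(c)] Volumetric Penrose inequality:
$m\ge2(V_0/\beta_n)^{\frac{n-2}n}$, where $V_0$ and $\beta_n$ are the Euclidean
volumes of $\Omega$ and of the unit ball.
\item[(d)] Rigidity: equality holds in any one of these if and only if $g$ is
the Riemannian Schwarzschild metric.
\end{itemize}
\end{thm}

For the second theorem put $\|A\|=\max_i|\kappa_i|$ and
\[
\Lambda_4=\tfrac53\,2^{-3/5}=1.099\ldots,\qquad
\Lambda_n=\frac{(n-1)^{\frac{n-2}{n-1}}}{\log_2(n-1)}\quad(n\ge5).
\]
Thus $\Lambda_n>1$, and $\Lambda_n\sim n/\log_2n$ as $n\to\infty$.

\begin{thm}\label{af}
Let $n\ge4$ and let $\Sigma\subset\R^n$ be a smooth closed embedded hypersurface,
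not necessarily connected.
\begin{itemize}
\item[(a)] With no assumption on the curvature,
\[
\frac1{(n-1)\omega_{n-1}}\int_\Sigma
\max\Big\{|H_0|,\frac{\|A\|}{\Lambda_n}\Big\}\,d\sigma_0
\ \ge\ \left(\frac{|\Sigma|}{\omega_{n-1}}\right)^{\frac{n-2}{n-1}}.
\]
\item[(b)] Inequality \eqref{mink} holds if $\|A\|\le\Lambda_nH_0$ on $\Sigma$.
In particular it holds for the boundary of every $2$-convex domain.
\end{itemize}
In both parts, equality holds if and only if $\Sigma$ is a round sphere.
\end{thm}

Together they give Jauregui's inequality with the optimal constant.

\begin{cor}\label{area}
Let $(M,g)$ be a conformally flat exterior with $H_0\ge0$ and boundary components
$\Sigma_1,\dots,\Sigma_k$. If $n\ge4$, assume that each $\Sigma_i$, taken by
itself, satisfies $\|A\|\le\Lambda_nH_0$, or is star-shaped, or is
outer-minimizing. Then
\[
m\ge2\sum_{i=1}^k\left(\frac{|\Sigma_i|}{\omega_{n-1}}\right)^{\frac{n-2}{n-1}},
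\]
with equality if and only if $g$ is the Riemannian Schwarzschild metric.
\end{cor}

All of this follows from Theorem~\ref{main} below. The main new point of
Theorem~\ref{mass} is (a). When $H_0\ge0$ it implies (b) and (c), and the proof
does not use the positive mass theorem; so the alternatives (i) and (ii) of
\cite[Theorem~1]{FS} can be dropped. When $H_0$ changes sign we use the inequality
$m\ge C_g(\Sigma)$ as an input: it is a known consequence of the positive mass
theorem \cite{Bray,HM}.

Theorem~\ref{af} is proved without flows. We use the
Aleksandrov--Bakelman--Pucci (ABP) method, following Cabr\'e \cite{C} and Brendle
\cite{B}. Brendle's Sobolev inequality gives \eqref{mink} for all mean-convex
$\Sigma$, but with the constant of the flat disc. We reach the constant of the
sphere by replacing the Laplacian with a quasilinear operator, and by using the
fact that $\Sigma$ bounds a domain. We do not prove \eqref{mink} for all
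mean-convex domains when $n\ge4$; see Remark~\ref{open}.

\section{Preliminaries}

Unless marked with $g$, all operators and measures are Euclidean. We write
$\omega=\omega_{n-1}$, $\nu$ for the unit normal pointing out of $\Omega$, and
$A=d\nu$ for the shape operator. Asymptotic flatness means that
$\partial^j(u-1)=O(|x|^{-q-j})$ for $j=0,1,2$ and some $q>\frac{n-2}2$, and that
$\Delta u$ is integrable. The conditions $R_g\ge0$ and $H_g=0$, and the
definition of the ADM mass, then read (see \cite{FS,J})
\begin{equation}\label{basic}
\Delta u\le0,\qquad u_\nu=-\frac{n-2}{2(n-1)}H_0u\ \text{ on }\Sigma,\qquad
m=-\frac2{(n-2)\omega}\lim_{r\to\infty}\int_{S_r}u_r .
\end{equation}

\begin{defn}
The \emph{capacity} $C_g(\Sigma)$ is the infimum of
$\frac1{(n-2)\omega}\int_M|\nabla_g\varphi|_g^2\,dV_g$ over locally Lipschitz
functions $\varphi$ that vanish on $\Sigma$ and tend to $1$ at infinity. For
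$g=\delta$ we write $C_0(\Sigma)$.
\end{defn}

The infimum is attained by the $g$-harmonic function with these boundary values,
and $\int_M|\nabla_g\varphi|_g^2\,dV_g=\int_Mu^2|\nabla\varphi|^2$. Throughout,
$\psi$ is the harmonic function on $M$ with $\psi=1$ on $\Sigma$ and $\psi\to0$ at
infinity. Thus $\int_M|\nabla\psi|^2=(n-2)\omega C_0$.

We quote four results. In the first three, $\Omega$ is any smooth bounded open set
with connected exterior.

\smallskip\noindent
(F1) \emph{Isocapacitary inequality} \cite{PS} (see also \cite{S}):
$C_0\ge(V_0/\beta_n)^{\frac{n-2}n}$.

\smallskip\noindent
(F2) \emph{Agostiniani--Mazzieri} \cite{AM}:
$\int_\Sigma|\nabla\psi|^2\big(H_0-\frac{n-1}{n-2}|\nabla\psi|\big)\ge0$, with
equality only if $\Omega$ is a ball.

\smallskip\noindent
(F3) \emph{Monotonicity for $p$-harmonic functions} \cite{AFM,BFM}. Let $1<p<n$,
let $\psi_p$ be the $p$-harmonic function on $M$ with $\psi_p=1$ on $\Sigma$ and
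$\psi_p\to0$ at infinity, and put $w=-(p-1)\log\psi_p$. For almost every $t>0$,
\[
\int_{\{w=t\}}|\nabla w|^{p-1}=e^t\int_\Sigma|\nabla w|^{p-1},\qquad
\int_{\{w=t\}}|\nabla w|^{p}\le e^{\frac{n-p-1}{n-p}t}\int_\Sigma|\nabla w|^{p}.
\]
Moreover $\|\nabla w\|_{L^p(\Sigma)}\le\frac{n-p}{n-1}\|H_0\|_{L^p(\Sigma)}$.

\smallskip\noindent
(F4) \emph{Mass-capacity inequality} (\cite{Bray} for $n=3$,
\cite[Theorem~1.5]{HM} for $n\ge3$). A complete asymptotically flat manifold with
$R_g\ge0$ and compact minimal boundary has $m\ge C_g$. Equality holds only if it
is isometric to the part of a Schwarzschild manifold outside the horizon. We need
this only when $H_0$ changes sign.

\smallskip
The constant $\Lambda_n$ comes from the following lemma.

\begin{lemma}\label{elem}
Let $d=n-1\ge3$. Put $a=\frac35$ if $d=3$ and $a=\frac{\log_2d}{d}$ if $d\ge4$, so
that $\Lambda_n=2^{-a}/a$. For $c\in[0,1]$ and $\theta=\frac{1+c}2$,
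\[
c+a\Lambda_n(1-c)\le\theta^{a},\qquad c+a(1-c)\ge\theta^{ad-1}.
\]
\end{lemma}

\begin{proof}
The first inequality is an equality at $c=0$ and $c=1$, and $\theta^a$ is concave
in $c$. If $d\ge4$, then $ad-1\ge1$, so $\theta^{ad-1}$ is convex. The second
inequality is an equality at $c=1$, and at $c=0$ it reads $a\ge2/d$, which is
true. If $d=3$, concavity gives
$\theta^{4/5}\le1-\frac45(1-\theta)=c+\frac35(1-c)$.
\end{proof}

\section{Model Case and Main Theorem}

The mass estimates come from one identity. For $f=1-\psi$ it is the computation
in \cite[proof of Theorem~5(I)]{FS}. We gain by allowing $f$ not to vanish on
$\Sigma$.

\begin{lemma}\label{ident}
Let $(M,g)$ be a conformally flat exterior, and let $f$ be harmonic on $M$, smooth
up to $\Sigma$, with $f\to1$ at infinity. Put
\[
Q(f)=\frac1{(n-1)\omega}\int_\Sigma H_0f^2-\frac2{(n-2)\omega}\int_M|\nabla f|^2 .
\]
Then
\begin{equation}\label{id}
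m=Q(f)+\frac2{(n-2)\omega}\int_M
\Big(u^2\Big|\nabla\frac fu\Big|^2-\frac{f^2}u\Delta u\Big).
\end{equation}
In particular $m\ge Q(f)$, with equality if and only if $u=f$.
\end{lemma}

\begin{proof}
Integrate
\[
\dv\Big(\frac{f^2}u\nabla u\Big)
=|\nabla f|^2-u^2\Big|\nabla\frac fu\Big|^2+\frac{f^2}u\Delta u
\]
over $B_r\setminus\Omega$. By \eqref{basic}, the boundary term on $\Sigma$ is
$\frac{n-2}{2(n-1)}\int_\Sigma H_0f^2$. Since $f-1=O(r^{2-n})$ and $2q>n-2$, we
have $(f^2/u-1)u_r=o(r^{1-n})$. Hence the boundary term on $S_r$ tends to
$-\frac{(n-2)\omega}2m$, which gives \eqref{id}. Both terms of the integrand in
\eqref{id} are non-negative, and they vanish identically exactly when $u=f$.
\end{proof}

\begin{ex}
The Riemannian Schwarzschild metric is given by a ball $\Omega=B_R$, with any
center, and $u=1+\psi=1+(R/r)^{n-2}$. Here $\MM=C_0=R^{n-2}$ and
$m=C_g=2R^{n-2}$, so all the inequalities of Section~1 are equalities. This
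suggests testing Lemma~\ref{ident} with $1+\psi$ on every domain, whatever the
boundary values of $u$ may be.
\end{ex}

\begin{thm}\label{main}
In {\rm(I)--(IV)} let $(M,g)$ be a conformally flat exterior.
\begin{itemize}
\item[(I)] $\MM<2C_0$, and
\[
m\ \ge\ \frac{2C_0\MM}{2C_0-\MM}\ \ge\ 4\MM-2C_0 .
\]
The first inequality is an equality if and only if $u$ is harmonic and constant on
$\Sigma$. Also, $m=4\MM-2C_0$ if and only if $g$ is Schwarzschild.
\item[(II)] {\rm(\cite{FS})} $C_g\le C_0+\frac m2$, with equality if $u$ is
harmonic.
\item[(III)] (Euclidean estimate.)
$C_0\le\frac1{(n-1)\omega}\int_\Sigma|H_0|$.
\item[(IV)] $m\ge2C_0$, with equality if and only if $g$ is Schwarzschild.
\item[(V)] (Euclidean estimate.) Let $d=n-1\ge3$, let $\Sigma\subset\R^n$ be any
smooth closed connected embedded hypersurface, and let
$\rho=\max\{|H_0|,\|A\|/\Lambda_n\}$. Then
\[
\int_\Sigma\rho\ \ge\ d\,\omega^{\frac1d}\,|\Sigma|^{\frac{d-1}d},
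\]
with equality if and only if $\Sigma$ is a round sphere.
\end{itemize}
\end{thm}

\section{Proof of Theorem \ref{main}}

\begin{proof}[{\bf Proof of (I)}]
Apply Lemma~\ref{ident} to $f_s=1+(s-1)\psi$, which equals $s$ on $\Sigma$:
\[
m\ge Q(f_s)=s^2\MM-2(s-1)^2C_0\qquad\text{for all }s\in\R .
\]
If $\MM\ge2C_0$, the right side is unbounded as $s\to\infty$. So $\MM<2C_0$. The
maximum over $s$ is $2C_0\MM/(2C_0-\MM)$, and the value at $s=2$ is $4\MM-2C_0$.

\smallskip\noindent{\bf Rigidity of (I).}
By Lemma~\ref{ident}, $m=\max_sQ(f_s)$ if and only if $u=f_s$ for some $s$. If
$m=Q(f_2)$, then $u=1+\psi$. The boundary condition in \eqref{basic} becomes
$|\nabla\psi|=\frac{n-2}{n-1}H_0$, so $\Omega$ is a ball by (F2), and $g$ is
Schwarzschild. The converse is the Model Case.
\end{proof}

\begin{proof}[{\bf Proof of (II)}]
Take $f=1-\psi$ in \eqref{id}, and use $f/u$ as a competitor for $C_g$. This gives
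$m\ge-2C_0+2C_g$. If $u$ is harmonic, then $f/u$ is $g$-harmonic and equality
holds.
\end{proof}

\begin{proof}[{\bf Proof of (III)}]
We follow the test function argument of \cite{BM,FS}, with (F3) in place of
inverse mean curvature flow. This avoids any restriction on $n$ or $\Sigma$. Let
$1<p<2$ and $b=\frac{n-2}{n-p}$. Since $(p-1)^2+p(2-p)=1$, H\"older's inequality
and (F3) give, for almost every $t$,
\[
\int_{\{w=t\}}|\nabla w|\le
\Big(\int_{\{w=t\}}|\nabla w|^{p-1}\Big)^{p-1}
\Big(\int_{\{w=t\}}|\nabla w|^{p}\Big)^{2-p}
\le e^{bt}\,|\Sigma|^{1-\frac1p}\,\|\nabla w\|_{L^p(\Sigma)} .
\]
Use $1-e^{-bw}$ as a competitor. By the coarea formula and (F3),
\[
(n-2)\omega C_0\le b^2\int_0^\infty e^{-2bt}\int_{\{w=t\}}|\nabla w|\;dt
\le\frac{n-2}{n-1}\,|\Sigma|^{1-\frac1p}\,\|H_0\|_{L^p(\Sigma)} .
\]
Now let $p\to1$.
\end{proof}

\begin{proof}[{\bf Proof of (IV)}]
If $H_0\ge0$, then (I) and (III) give $m\ge4\MM-2C_0\ge2C_0$, and the case of
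equality follows from (I).

In general we first replace $u$ by a harmonic function. For large $R$, solve
$\Delta_gz_R=\frac{n-2}{4(n-1)}R_gz_R$ on $B_R\setminus\Omega$, with
$\partial_\nu z_R=0$ on $\Sigma$ and $z_R=1$ on $S_R$. Since $R_g\ge0$, the solution
exists and $0<z_R\le1$. The function $uz_R$ is harmonic and satisfies the same
boundary condition on $\Sigma$ as $u$. By the maximum principle,
\[
(\min_{S_R}u)(1-\psi)\le uz_R\le u .
\]
So, as $R\to\infty$, a subsequence converges locally smoothly to a harmonic function
$\tilde u$ with that boundary condition and $1-\psi\le\tilde u\le u$. By Hopf's
lemma, $\tilde u>0$ on $\Sigma$ as well. Hence
$\tilde g=\tilde u^{\frac4{n-2}}\delta$ defines a conformally flat exterior, of
mass $\tilde m$ say. Lemma~\ref{ident}, applied to $g$ and to $\tilde g$, gives
$m\ge Q(\tilde u)=\tilde m$. By (F4) and (II),
$\tilde m\ge C_{\tilde g}=C_0+\tilde m/2$. Therefore $m\ge\tilde m\ge2C_0$.

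\smallskip\noindent{\bf Rigidity of (IV).}
If $m=2C_0$, then $\tilde m=C_{\tilde g}$. By (F4), $\Sigma$ is connected and
totally geodesic for $\tilde g$. It is then umbilic in $\R^n$, hence a round sphere.
So $\MM=C_0$ and $m=4\MM-2C_0$, and (I) applies.
\end{proof}

\begin{proof}[{\bf Proof of (V)}]
In this proof $\nabla$, $\nabla^2$ and $\dv$ are those of $\Sigma$, $|\cdot|$
applied to a set is its $d$-dimensional Hausdorff measure, and $\Omega$ is the
bounded domain enclosed by $\Sigma$. After a dilation we may assume that
\begin{equation}\label{norm}
\int_\Sigma\rho=d\,|\Sigma| .
\end{equation}
We must then show that $|\Sigma|\ge\omega$.

\smallskip\noindent{\bf The equation.}
Fix $\varepsilon\in(0,1)$, and let $a$ be as in Lemma~\ref{elem}. Choose a smooth
non-decreasing function $F:[0,\infty)\to[1,\infty)$, constant on $[1,\infty)$, with
\[
F(s)=\Big(\frac{1+\sqrt{1-s}}2\Big)^{-a}\qquad\text{for }0\le s\le1-\varepsilon^2 .
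\]
There is a function $v\in C^2(\Sigma)$ such that
\begin{equation}\label{pde}
\dv\big(F(|\nabla v|^2)\nabla v\big)=d-\rho .
\end{equation}
Indeed, let $G'=F/2$. The Hessian of $X\mapsto G(|X|^2)$ is $FI+2F'X\otimes X$,
which lies between two positive multiples of $I$. So
$\int_\Sigma\big(G(|\nabla v|^2)+(d-\rho)v\big)$ has a minimizer among $W^{1,2}$
functions of mean zero, and by \eqref{norm} it is a weak solution of \eqref{pde}.
The equation is uniformly elliptic and $\rho$ is Lipschitz. The De~Giorgi--Nash
and Schauder theories \cite[Chapter~4]{LU} therefore give $v\in C^2$.

Write \eqref{pde} as $\tr(L\nabla^2v)=d-\rho$, where
$L=FI+2F'\nabla v\otimes\nabla v$. Where $|\nabla v|^2<1-\varepsilon^2$, put
\[
c=\sqrt{1-|\nabla v|^2},\qquad\theta=\frac{1+c}2,
\]
and write $\nabla v=|\nabla v|e$ with $|e|=1$. Differentiating $F$, we find
\[
L=\theta^{-a}\Big(I+a\,\frac{1-c}{c}\,e\otimes e\Big).
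\]
Thus $c\tr(LA)=\theta^{-a}\big(cH_0+a(1-c)A(e,e)\big)$ and
$c\det L=\theta^{-ad}\big(c+a(1-c)\big)$. Since $|H_0|\le\rho$ and
$|A(e,e)|\le\Lambda_n\rho$, Lemma~\ref{elem} yields
\begin{equation}\label{L}
c\,|\tr(LA)|\le\rho,\qquad\det L\ge\frac1{c\,\theta}.
\end{equation}

\smallskip\noindent{\bf The contact sets.}
Define a convex function on $\R^n$ by
\[
h(\xi)=\max_{x\in\Sigma}\big(x\cdot\xi-v(x)\big).
\]
Let $\mathcal D$ be the set where $h$ is differentiable; it is a Borel set of full
measure. Every maximizer $x$ is a subgradient of $h$ at $\xi$. So for
$\xi\in\mathcal D$ the maximizer is unique and equals $Dh(\xi)$.

Fix $r>0$ with $\varepsilon^2<1-r^2<\varepsilon$ such that
$|S_r\setminus\mathcal D|=0$ and $|\{|\nabla v|=r\}|=0$, where $S_r=\{|\xi|=r\}$.
Almost every $r$ in this range has these properties. On the open set
$D_r=\{|\nabla v|<r\}\subset\Sigma$ put
\[
t=\sqrt{r^2-|\nabla v|^2}\in(0,c),\qquad
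T_\pm=\nabla v\pm t\nu,\qquad B_\pm=\nabla^2v\pm tA .
\]
The maps $T_\pm:D_r\to S_r$ are $C^1$. Define the Borel sets
\[
E_\pm=\{x\in D_r:\ T_\pm(x)\in\mathcal D,\ Dh(T_\pm(x))=x\},\qquad E=E_+\cup E_- .
\]
We will twice use the following fact. If $\xi=T_\pm(x)$, then the orthogonal
projection $\xi^\perp\to T_x\Sigma$ has Jacobian $|\xi\cdot\nu|/|\xi|=t/r$.

\begin{claim}\label{cover}
$\displaystyle\ \omega r^{d-1}\le
\int_{E_+}\theta\,\frac ct+\int_{E_-}\theta\,\frac ct$.
\end{claim}

\begin{proof}
Let $\xi\in S_r\cap\mathcal D$ and $x=Dh(\xi)$. The tangential part of $\xi$ at $x$
is $\nabla v(x)$. If $|\nabla v(x)|=r$, then $\xi=\nabla v(x)$ lies in the image of a
null set under a $C^1$ map. Otherwise $\xi=T_\pm(x)$ and $x\in E_\pm$ for one choice
of sign. So $T_+(E_+)\cup T_-(E_-)$ has full measure in $S_r$.

Let $x\in E_\pm$ and $\xi=T_\pm(x)$. The function $y\mapsto v(y)-y\cdot\xi$ on
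$\Sigma$ has a minimum at $x$, with Hessian $B_\pm$. Hence $B_\pm\ge0$. By
\eqref{pde}, \eqref{L} and $t<c$,
\[
\tr(LB_\pm)=d-\rho\pm t\tr(LA)\le d .
\]
The eigenvalues of $LB_\pm$ are non-negative, so $\det(LB_\pm)\le1$ by the
arithmetic-geometric mean inequality. By \eqref{L}, $\det B_\pm\le c\,\theta$.

The differential $dT_\pm$ takes values in $\xi^\perp$, and its tangential part is
$B_\pm$. So the Jacobian of $T_\pm$ at $x$ is
$\frac rt\det B_\pm\le r\theta\frac ct$. The claim follows from the area formula.
\end{proof}

A point may lie in both $E_+$ and $E_-$, and it is then counted twice. (The same
two-valuedness occurs in optimal transport between hypersurfaces \cite{GM}.) The
next claim compensates for this with area that is not counted at all.

\begin{claim}\label{exit}
$\displaystyle\ |\Sigma\setminus E|\ge\int_{E_-}\frac tr$.
\end{claim}

\begin{proof}
Let $x\in E_-$ and $\xi=T_-(x)$. Since $\xi\cdot\nu<0$, the ray $x+s\xi$, $s>0$,
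enters $\Omega$, and so it meets $\Sigma$ again. Put
\[
\ell(x)=\max\{s:\ x+s\xi\in\Sigma\}>0,\qquad y(x)=x+\ell(x)\xi .
\]
The function $\ell$ is upper semicontinuous, so $y$ is a Borel map. Since $x$ is the
unique maximizer for $\xi$, we have $v(y)-v(x)>(y-x)\cdot\xi=r|y-x|$. If $y$ were a
maximizer for some $\xi'\in S_r$, we would have
$v(y)-v(x)\le(y-x)\cdot\xi'\le r|y-x|$. Hence
\begin{equation}\label{out}
y(E_-)\subset\Sigma\setminus E .
\end{equation}

Consider the convex, $r$-Lipschitz function
$\phi(z)=\max_{\xi'\in S_r}(z\cdot\xi'-h(\xi'))$ on $\R^n$. For $s>0$ and
$\xi'\in S_r$,
\[
(x+s\xi)\cdot\xi'-h(\xi')\le v(x)+s\,\xi\cdot\xi'\le v(x)+sr^2,
\]
with equality throughout if and only if $\xi'=\xi$. So
$\phi(x+s\xi)=v(x)+sr^2$. Moreover the point $x+s\xi$ determines $\xi$, and hence
$x=Dh(\xi)$. Thus the open rays from distinct points of $E_-$ are disjoint. In
particular $y$ is injective, so it maps Borel sets to Borel sets.

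Partition $E_-$ into countably many Borel sets $P_i$, with rational numbers $\tau_i$
such that $v<\tau_i<v+\ell r^2$ on $P_i$. Define a $C^1$ map on $D_r$ by
\[
z_i(x)=x+s_i(x)T_-(x),\qquad s_i=\frac{\tau_i-v}{r^2}.
\]
On $P_i$ we have $0<s_i<\ell$, so $z_i$ is injective there, $\phi(z_i)=\tau_i$ and
$\phi(y)=\tau_i+r|y-z_i|$. Since $\phi$ is $r$-Lipschitz, $z_i(x)$ is the point of
the closed convex set $\{\phi\le\tau_i\}$ nearest to $y(x)$. Projection onto a closed
convex set is $1$-Lipschitz, so $|z_i(P_i)|\le|y(P_i)|$.

For $x\in P_i$ and $X\in T_x\Sigma$,
\[
dz_i(X)=X-\frac{\xi\cdot X}{r^2}\,\xi+s_i\,dT_-(X)\ \in\ \xi^\perp .
\]
The tangential part of $dz_i$ is $I-r^{-2}\nabla v\otimes\nabla v+s_iB_-$. As
$B_-\ge0$, its determinant is at least
$\det(I-r^{-2}\nabla v\otimes\nabla v)=t^2/r^2$. So the Jacobian of $z_i$ on $P_i$ is
at least $t/r$, and the area formula gives
\[
|y(P_i)|\ge|z_i(P_i)|\ge\int_{P_i}\frac tr .
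\]
The sets $y(P_i)$ are disjoint. Sum over $i$ and use \eqref{out}.
\end{proof}

\noindent{\bf Conclusion.}
On $D_r$ put $\eta_r=\frac ct-1\ge0$. Then $\theta\frac ct\le\theta+\eta_r$ and
$c\le\frac tr+\eta_r$. Since $\theta\le1$ and $2\theta=1+c$, we also have
\[
\theta\,(1_{E_+}+1_{E_-})\le1_E+c\,1_{E_-}.
\]
Claims \ref{cover} and \ref{exit} now give
\begin{equation}\label{almost}
\omega r^{d-1}\le|E|+\int_{E_-}\frac tr+3\int_{D_r}\eta_r
\le|\Sigma|+3\int_{D_r}\eta_r .
\end{equation}

We remove the error term by averaging over $r$; note that $v$ does not depend on
$r$. Put $\lambda=1-r^2$. A point with $|\nabla v|^2<1-\varepsilon^2$ lies in $D_r$
exactly when $\lambda<c^2$, and then $\eta_r=(1-\lambda/c^2)^{-1/2}-1$. For every
$c>0$,
\[
\int_0^{c^2}\Big(\big(1-\lambda/c^2\big)^{-1/2}-1\Big)\frac{d\lambda}\lambda=2\log2 .
\]
Integrate \eqref{almost} against $d\lambda/\lambda$ over
$(\varepsilon^2,\varepsilon)$ and divide by $\log(1/\varepsilon)$. We obtain
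\[
\omega(1-\varepsilon)^{\frac{d-1}2}\le
\Big(1+\frac{6\log2}{\log(1/\varepsilon)}\Big)|\Sigma| .
\]
This no longer involves $v$. Letting $\varepsilon\to0$ gives $|\Sigma|\ge\omega$.

\smallskip\noindent{\bf Rigidity of (V).}
On a round sphere $\rho=H_0$, and equality holds. For the converse we use a Gauss
map argument in the manner of Almgren \cite{Alm}. Suppose equality holds, and scale
so that $|\Sigma|=\omega$ and $\int_\Sigma\rho=d\,\omega$. By the inequality just
proved, $\Sigma$ minimizes $\int\rho-d\,\omega^{1/d}|\Sigma|^{(d-1)/d}$.

Let $U\subset\Sigma$ be the non-empty open set where $A$ is positive definite. There
$\|A\|<H_0$, so $\rho=H_0$, and this persists under small variations compactly
supported in $U$. For a normal speed $\zeta$, the first variations of $\int H_0$ and
of the area are $\int(H_0^2-|A|^2)\zeta$ and $\int H_0\zeta$. Hence
\[
H_0^2-|A|^2=(d-1)H_0\qquad\text{on }U .
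\]
Let $p_k=\sigma_k(\kappa)/\binom dk$. The equation says that $p_2=p_1$. By Newton's
inequalities $p_k/p_{k-1}$ is non-increasing in $k$, so $p_d\le\dots\le p_2=p_1$ on
$U$. If a unit vector $\xi$ is a regular value of $\nu$, then the maximum of
$x\cdot\xi$ on $\Sigma$ is attained in $U$. By Sard's theorem, $\nu(U)$ has full
measure in the unit sphere. Therefore
\[
\omega\le\int_Up_d\le\int_Up_1\le\frac1d\int_\Sigma\rho=\omega .
\]
So $p_d=p_1$ on $U$, and since $d\ge3$ we get $p_1=p_2=p_3$. Equality in Newton's
inequality $p_2^2\ge p_1p_3$ forces the positive numbers $\kappa_i$ to be equal, and
then $A=I$ on $U$. It follows that $U$ is also closed. Hence $U=\Sigma$, and $\Sigma$
is a unit sphere.
\end{proof}

\section{Applications of the Main Theorem}

\begin{proof}[{\bf Proof of Theorem \ref{mass}}]
By (I) and (IV), $m\ge4\MM-2C_0\ge4\MM-m$, which is (a). The first inequality of (b)
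is (IV), and with (II) it gives $C_g\le C_0+\frac m2\le m$. Part (c) follows from
(IV) and (F1).

Equality in (a) forces $m=4\MM-2C_0$. Equality in (b) or (c) forces $m=2C_0$. In
either case $g$ is Schwarzschild, by (I) or (IV). The converse is the Model Case.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{af}}]
Apply (V) to each component of $\Sigma$ and add. Since $s\mapsto s^{\frac{n-2}{n-1}}$
is strictly subadditive on $(0,\infty)$, we obtain (a), with equality only for a
single round sphere. If $\|A\|\le\Lambda_nH_0$, the integrand in (a) is $H_0$, which
gives \eqref{mink}. For a $2$-convex domain we have $H_0\ge0$ and
$H_0^2-|A|^2\ge0$, so $\|A\|\le|A|\le H_0\le\Lambda_nH_0$.
\end{proof}

\begin{proof}[{\bf Proof of Corollary \ref{area}}]
By Theorem~\ref{mass}(a), $m\ge2\sum_i\MM(\Sigma_i)$. Each $\Sigma_i$ satisfies
\eqref{mink}: by \cite{LL} if $n=3$, and otherwise by Theorem~\ref{af}(b),
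\cite{GL} or \cite{AFM}, respectively. The case of equality follows from
Theorem~\ref{mass}(d).
\end{proof}

\begin{remark}
The extended Minkowski inequality of \cite{AFM} states that
$\frac1{(n-1)\omega}\int_\Sigma|H_0|\ge(|\partial\Omega^*|/\omega)^{\frac{n-2}{n-1}}$,
where $\Omega^*$ is the outward-minimizing hull of $\Omega$. With
Theorem~\ref{mass}(a), it gives
$m\ge2(|\partial\Omega^*|/\omega)^{\frac{n-2}{n-1}}$ for every conformally flat
exterior with $H_0\ge0$. By the isoperimetric inequality, this is stronger than
Theorem~\ref{mass}(c).
\end{remark}

\begin{remark}\label{open}
For $n\ge4$ we leave open whether \eqref{mink} and Corollary~\ref{area} hold under
the sole assumption $H_0\ge0$. In our proof $\|A\|$ enters only through the term
$a(1-c)A(e,e)$ in $c\tr(LA)$. This term vanishes for $a=0$, which is the Laplacian
used in \cite{B}, but then the determinant bound in \eqref{L} fails. We do not claim
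that $\Lambda_n$ is optimal.
\end{remark}

\end{document}
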